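\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\IMP}{\mathrm{IMP}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\runin}[1]{\par\smallskip\noindent\textbf{#1}\quad}

\title{Polynomial Calculus in Positive Characteristic:\\ A Dichotomy for Refutations and Ideal Membership}
\author{Claude}
\date{Autonomous unpublished manuscript}

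\begin{document}
\maketitle

\begin{abstract}
We determine, for every field, the constraint languages on which Polynomial Calculus ($\PC$) works in bounded degree. Let $\Gamma$ be a finite constraint language over a finite domain, and let the field have characteristic $p$. If $\Gamma$ has weak near-unanimity polymorphisms of all arities $m\ge3$ not divisible by $p$, then all unsatisfiable instances of $\CSP(\Gamma)$ have $\PC$ refutations of constant degree. Otherwise some instances require linear degree. Such a classification of refutations was known in characteristic zero, where the boundary is bounded width. In positive characteristic the boundary is strictly wider, and it is different for each prime.

The same condition, with idempotent polymorphisms, characterizes the languages for which $\PC$ derives every bounded-degree member of the ideal of an instance in bounded degree. The step from refutations to membership rests on a theorem that holds over every field and for every language with an idempotent weak near-unanimity polymorphism: a member of the ideal of bounded degree is a sum of members that each involve a bounded number of variables. We also show that coset constraints over any finite $p$-group have Nullstellensatz refutations of constant degree in characteristic $p$. All lower bounds are unconditional.
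\end{abstract}

\section{Introduction}

Given polynomials $f,f_1,\dots,f_s$ over a field $\F$, the \emph{Ideal Membership Problem} ($\IMP$) is to decide whether $f\in\langle f_1,\dots,f_s\rangle$. \emph{Polynomial Calculus} ($\PC$) \cite{CEI96} certifies a positive answer line by line. Starting from the generators, it forms linear combinations and multiplies by indeterminates until $f$ appears. A derivation of $1$ is a \emph{refutation}. The \emph{degree} of a derivation is the largest degree of a line. Over a finite field, a derivation of constant degree can be found in polynomial time whenever one exists.

\runin{$\PC$-$\IMP_d(\Gamma)$.}
An instance of the constraint satisfaction problem $\CSP(\Gamma)$ gives rise to an ideal whose zeros are its solutions. Mastrolilli \cite{Mas21} and Bulatov and Rafiey \cite{BR22} study membership in these ideals for polynomials of degree at most $d$, a problem denoted $\IMP_d(\Gamma)$. Bortolotti and Mastrolilli \cite{BM26} ask for which $\Gamma$ membership can be certified by $\PC$ in bounded degree, and call this problem $\PC$-$\IMP_d(\Gamma)$. Over $\mathbb{Q}$ they classify the Boolean languages and treat median operations on larger domains. The case $d=0$ is the problem of refuting unsatisfiable instances.

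\runin{The role of the characteristic.}
In characteristic zero, $\PC$ refutes $\CSP(\Gamma)$ in bounded degree exactly when $\Gamma$ has bounded width, that is, when local consistency checking already suffices \cite{AO19}. In characteristic $p>0$ it can do more. It solves linear equations modulo $p$, although not modulo any other prime \cite{BGIP01}, and it can alternate this linear algebra with local propagation. Languages that need both techniques were the main obstacle to the $\CSP$ dichotomy theorem, and Bulatov \cite{Bul17} and Zhuk \cite{Zhu20} handle them with intricate recursive algorithms. To our knowledge, the languages with bounded-degree refutations had not been determined for any prime $p$.

\runin{Our contributions.}
We show that the equations modulo other primes are the only obstruction. An operation $w$ of arity $m\ge3$ is a \emph{weak near-unanimity} operation (WNU) if
\[
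w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y).
\]
It is \emph{idempotent} if $w(x,\dots,x)=x$. In the following theorems $\Gamma$ is a finite language over a finite domain $\Lambda$, and $\F$ is a field of characteristic $p$. We allow $p=0$, which divides no positive integer. The polynomial encoding may be any of the usual ones (Section~\ref{sec:enc}), and $n$ is the number of variables.

\begin{theorem}[Refutations]\label{th:refutation}
If $\Gamma$ has a WNU polymorphism of every arity $m\ge3$ not divisible by $p$, then the unsatisfiable instances of $\CSP(\Gamma)$ have $\PC$ refutations over $\F$ of degree bounded by a constant. Otherwise there is an infinite family of unsatisfiable instances, with $O(n)$ constraints, whose refutations require degree $\Omega(n)$.
\end{theorem}

\begin{theorem}[Membership]\label{th:membership}
If $\Gamma$ has an idempotent WNU polymorphism of every arity $m\ge3$ not divisible by $p$, then for each $d$ there is a constant $K$ such that every polynomial of degree at most $d$ in the ideal of an instance has a $\PC$ derivation over $\F$ of degree at most $K$. Otherwise, for some fixed $d$, there is an infinite family of instances with a member of degree at most $d$ whose derivations require degree $\Omega(n)$.
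\end{theorem}

For example, a tractable core language whose only affine behaviour is modulo $2$ is decided by bounded-degree $\PC$ over $\F_2$, however the linear and the nonlinear parts are interleaved. The proof does not use the algorithms of Bulatov and Zhuk or their analysis. Theorem~\ref{th:membership} follows from the refutation bound and the next theorem, which places no restriction on the characteristic.

\begin{theorem}[Locality]\label{th:locality}
Suppose that $\Gamma$ has an idempotent WNU polymorphism. For each $d$ there is a constant $K$ such that every polynomial of degree at most $d$ in the ideal of an instance is a sum of members of that ideal, each involving at most $K$ variables of the instance.
\end{theorem}

Both upper bounds are proved by reduction to a class of nilpotent algebras that we call \emph{primary}. For these the static Nullstellensatz system suffices (Section~\ref{sec:primary}). For refutations, we shrink all domains of one isomorphism type simultaneously, so that only a bounded number of rounds is needed (Section~\ref{sec:refutations}). For locality, we regard the members of the ideal as a module over a monoid of maps of the solution set, and remove one simple factor at a time (Section~\ref{sec:locality}).

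Our constants are large, and we do not prove that $K$ is linear in $d$. In characteristic zero, Theorem~\ref{th:membership} concerns degree only and not bit-size.

\runin{Related work.}
For $p=0$, Theorem~\ref{th:refutation} is due to Atserias and Ochremiak \cite{AO19}, building on \cite{BK14}. For $p>0$, the closest upper bounds that we know are those of Barto, Hadek and Zhuk \cite{BHZ26}. They show that constant levels of the $\Z_p$ relaxation, which is dual to Nullstellensatz, solve coset constraints over the dihedral group of order $8$ and equations modulo $p^2$. Corollary~\ref{cor:groups} extends this to all $p$-groups. For membership over $\mathbb{Q}$, derivations of bounded degree were given for semilattice and dual discriminator polymorphisms \cite{BMV25} and for medians on chains \cite{BM26}.

Our lower bounds are those of \cite{BGIP01}, transported by standard reductions as in \cite{AO19,BM26,BR22}. The new part of this paper is the upper bounds, and they borrow several ideas. The systems of Section~\ref{sec:refutations} are the analogue over a field of \'O Conghaile's cohomological consistency \cite{OC22}. Absorption and pointing terms come from \cite{BK12,BKS15}, and the division into cases follows that of \cite{Zhu21}. Finding a retraction by solving an auxiliary instance is an idea of Mar\'oti \cite{Mar}, also used in \cite{Bul17}. Primary algebras are instances of the E-minimal algebras of Hobby and McKenzie \cite{HM88}, and Lemma~\ref{lem:triangular} is a version of their structure theorem. Reducing a simple module of a monoid by an idempotent is classical \cite{Ste16}.

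\section{Preliminaries}

\runin{$\CSP$s and polymorphisms.}
An \emph{instance} $I$ has a finite set $V$ of variables, a finite nonempty domain $A_v$ for each $v\in V$, and constraints $(S,C)$ with $\emptyset\ne S\subseteq V$ and $C\subseteq A_S:=\prod_{v\in S}A_v$. Its solution set is $\Sol(I)\subseteq A_V$. For $R\subseteq A_V$ we write $R_S$ for the projection to $S$. In an instance of $\CSP(\Gamma)$, all domains are $\Lambda$ and each constraint applies a relation of $\Gamma$ to a tuple of variables, possibly with repetitions. A \emph{polymorphism} of $\Gamma$ is an operation on $\Lambda$ that preserves all its relations coordinatewise. The language is a \emph{core} if its unary polymorphisms are permutations.

\runin{Algebras.}
Until Section~\ref{sec:dichotomy} we fix $m\ge3$. An \emph{algebra} is a finite nonempty set with an idempotent $m$-ary WNU $w$. A \emph{subuniverse} is a subset closed under $w$. Singletons and congruence classes are subuniverses.

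A \emph{term map} is a map $x\mapsto t(x,\bar c)$, where $t$ is a term in $w$ and $\bar c$ is a tuple of constants. Term maps form a monoid that contains the constant maps. Two term maps given by the same term are \emph{twins}. A map is \emph{nilpotent} if some iterate of it is constant. We use the standard fact that, in a finite semigroup, every sufficiently long product can be written with an idempotent factor.

Put $u(x,y)=w(x,y,\dots,y)$. Suppose that $A$ has at most $N$ elements and that each map $u(\cdot,y)$ is a permutation. Its inverse is then its $(N!-1)$-st iterate, which is given by a term $u'(\cdot,y)$. The term
\begin{equation}\label{eq:maltsev}
\mu(x,y,z)=u'\bigl(w(x,z,y,\dots,y),\,y\bigr)
\end{equation}
is a \emph{Mal'tsev} term: $\mu(x,y,y)=\mu(y,y,x)=x$.

An \emph{$(N,r)$-instance} is an instance whose domains are algebras with at most $N$ elements, and whose constraints are subuniverses on at most $r$ variables. Let $e=(e_v)_{v\in V}$ be a family of maps with $e_v\circ e_v=e_v$ that sends every constraint into itself. The \emph{retract} $e(I)$ has the domains $e_v(A_v)$, with operations $e_v\circ w$, and the constraints $e(C)$. It is an $(N,r)$-instance, and its solutions are the solutions of $I$ fixed by $e$.

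A nonempty subuniverse $C$ \emph{absorbs} $A$ if some term of arity at least $2$ takes a value in $C$ whenever all but one of its arguments lie in $C$. We call $A$ \emph{absorption-free} if no proper subuniverse absorbs it. Quotients and finite products of absorption-free algebras are absorption-free; for a product, consider a projection and its fibres. A relation is \emph{subdirect} if it projects onto every factor. An algebra $A$ is \emph{abelian} if the diagonal is a class of a congruence of $A^2$. We need two published results.

\begin{theorem}[Absorption Theorem \cite{BK12}]\label{th:absorption}
Let $A,B$ be absorption-free algebras. A subdirect subuniverse of $A\times B$ that is connected as a bipartite graph equals $A\times B$.
\end{theorem}

\begin{theorem}[\cite{HM88,BKS15}; {\cite[Lemma 4.1]{Zhu21}}]\label{th:abelian}
An abelian algebra carries the structure of an abelian group, of order prime to $m$, in which $w=(x_1+\dots+x_m)/m$. In particular, a simple abelian algebra is $\F_q$ with this operation, for a prime $q\nmid m$.
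\end{theorem}

\subsection{Polynomial encodings}\label{sec:enc}

Fix an injection of $\Lambda$ into $\F^\ell$. One may take $\ell=1$ when $\Lambda\subseteq\F$, as in \cite{BM26}, or use unit vectors. Each variable is represented by $\ell$ indeterminates and contributes a fixed generating set of the vanishing ideal of the image of $\Lambda$; these are the \emph{domain polynomials}. Each constraint contributes fixed polynomials whose common zeros, among encoded tuples, form its relation. Modulo the domain polynomials, the polynomial ring is the ring of functions $\Lambda^V\to\F$. Hence the ideal of the instance consists of all polynomials that vanish on its solutions.

It is convenient to work with these functions directly. For any instance $I$, let $\Fun_k$ be the span of the functions $A_V\to\F$ that depend on at most $k$ variables. For $s\in A_S$, let $\one_s$ be the indicator function of $x_S=s$.
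\begin{itemize}
\item $\NS_k(I)$ is the span of the \emph{local axioms}: the functions $\one_s$ such that $|S|\le k$ and $s\in A_S$ violates a constraint whose variables lie in $S$.
\item $\PC_k(I)$ is the least subspace of $\Fun_k$ that contains $\NS_k(I)$ and contains $fg$ whenever $f\in\PC_k(I)\cap\Fun_{k-1}$ and $g$ depends on one variable.
\end{itemize}
Note that $\NS_k(I)\cdot\Fun_j\subseteq\NS_{k+j}(I)$. Choose for each $v$ a basis of the functions on $A_v$ that contains the constant $1$. Products of these form the \emph{product basis} of the functions on $A_V$, and the products with at most $k$ nonconstant factors form a basis of $\Fun_k$.

\begin{lemma}\label{lem:encoding}
Fix $\Gamma$ and the encoding. If a polynomial has a $\PC$ derivation of degree $k$, then its function lies in $\PC_{k+O(1)}(I)$. Conversely, if a polynomial of degree at most $k\ge1$ defines a function in $\PC_k(I)$, then it has a derivation of degree $O(k)$.
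\end{lemma}

\begin{proof}
The first claim follows line by line. For the second, represent the chosen basis of the functions on $\Lambda$ by fixed polynomials. The product basis then gives each $g\in\Fun_k$ a normal form $\hat g$ of degree $O(k)$, linear in $g$. By reducing one variable at a time, the difference between a polynomial of degree $\delta$ and its normal form is derived from the domain polynomials in degree $O(\delta)$. A local axiom is a product of indicators, one of which lies in the ideal of a single constraint and so has a derivation of constant degree. By induction on the construction of $\PC_k(I)$, every $\hat g$ with $g\in\PC_k(I)$ is derived in degree $O(k)$.
\end{proof}

\begin{lemma}[Substitution]\label{lem:subst}
Assign to each variable of $I$ a function of at most $c$ variables of an instance $J$. Suppose that each constraint of $I$ is then implied by one constraint of $J$ on at most $c$ variables. This substitution maps $\PC_k(I)$ into $\PC_{c(k+1)}(J)$.
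\end{lemma}

\begin{proof}
A local axiom becomes a function of at most $ck$ variables that vanishes whenever a certain constraint of $J$ holds. It therefore lies in $\NS_{c(k+1)}(J)$. One multiplication is simulated by multiplications by $c$ indicators of single variables, and by linear combinations.
\end{proof}

\section{Primary algebras}\label{sec:primary}

\begin{definition}
An algebra is \emph{primary} if every map $u(\cdot,y)$ is a permutation and, for every term $t$, the maps $t(\cdot,\bar c)$ are either all permutations or all nilpotent.
\end{definition}

One-element algebras are primary, and so are subalgebras and quotients of primary algebras. An idempotent term map of a primary algebra is the identity or a constant.

Call a Mal'tsev operation on $\F_q^h$ \emph{triangular} if it has the form
\[
\mu(x,y,z)_i=x_i-y_i+z_i+\eta_i(x_{<i},y_{<i},z_{<i}),\qquad i=1,\dots,h,
\]
with arbitrary functions $\eta_i$. The maps $x\mapsto\mu(x,y,z)$ are then \emph{unitriangular}: they add to each coordinate a function of the earlier ones. The unitriangular maps form a $q$-group of permutations.

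\begin{lemma}\label{lem:triangular}
A primary algebra $A$ with $|A|>1$ can be identified with $\F_q^h$, for a prime $q\nmid m$, in such a way that every Mal'tsev term is triangular.
\end{lemma}

\begin{proof}
We show by induction on $|A|$ that there are coordinates in which $w(x^1,\dots,x^m)_i$ equals $(x^1_i+\dots+x^m_i)/m$ plus a function of the earlier coordinates. The $i$-th coordinate of any term is then a linear form in the $i$-th coordinates plus such a function. For a Mal'tsev term, the identities force the coefficients $1,-1,1$.

Let $J$ be the set of term maps that are not permutations. Its idempotents are constant, so long products of its members are constant. Take a longest product that is not constant, possibly the empty one. Every member of $J$ is constant on its image. The relation ``$\varphi(a)=\varphi(b)$ for all $\varphi\in J$'' is preserved by term maps, so it is a congruence, and it has a class $Z$ with $|Z|>1$. Fix $o\in Z$, and let $\mu$ be as in \eqref{eq:maltsev}. We claim:
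\begin{quote}
$(*)$ If term maps $\varphi,\psi$ agree at $o$, and become equal when all their constants are replaced by $o$, then they agree on $Z$.
\end{quote}
Indeed, $x\mapsto\mu(\varphi(x),\psi(x),o)$ is a twin of a constant map. It therefore lies in $J$ and equals $o$ on all of $Z$. For $z\in Z$, the map $y\mapsto\mu(y,\psi(z),o)$ is a twin of the identity, so it is injective. It sends both $\varphi(z)$ and $\psi(z)$ to $o$, which proves $(*)$.

For $z\in Z$ put $\tau_z(x)=\mu(z,o,x)$. This is a twin of the identity, hence a permutation. For a term $t$, let $t_i(z)=t(o,\dots,z,\dots,o)\in Z$, with $z$ in position $i$. Applying $(*)$ to both sides, as functions of $z$, gives
\begin{equation}\label{eq:central}
t(x^1,\dots,\tau_z(x^i),\dots,x^j)=\tau_{t_i(z)}\bigl(t(x^1,\dots,x^j)\bigr).
\end{equation}
Take $t=\mu$ with arguments $(z',o,x)$ and $i=1,3$. We get $\tau_{\tau_z(z')}=\tau_z\tau_{z'}=\tau_{z'}\tau_z$. Thus the maps $\tau_z$ form an abelian group, which we identify with $Z$. It acts freely, because $z\mapsto\mu(z,o,x)$ is a twin of the identity.

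For $t=w$, every $t_i$ is $u(\cdot,o)$. Applying \eqref{eq:central} in all $m$ positions at $(o,\dots,o)$ gives $m\cdot u(z,o)=z$. So multiplication by $m$ is a bijection of $Z$, with inverse $u(\cdot,o)$. Choose $\tau$ in this group of prime order $q$. Then $q\nmid m$ and
\[
w(\tau^{a_1}x^1,\dots,\tau^{a_m}x^m)=\tau^{(a_1+\dots+a_m)/m}\,w(x^1,\dots,x^m).
\]
Hence the orbits of $\tau$ form a congruence. The quotient is primary, so it is trivial or has coordinates over a prime $q'$. Choose a representative of each orbit, and let the last coordinate of $x$ be the power of $\tau$ that takes the representative to $x$. This gives $w$ the required form, provided that $q'=q$.

To check this, put $x\oplus y=\mu(x,o,y)$ and consider the term map $x\mapsto((x\oplus x)\oplus\cdots)\oplus x$ with $q$ summands. By \eqref{eq:central} it is constant on the orbits of $\tau$, so it is nilpotent. If $q'\ne q$, it induces a permutation of the nontrivial quotient, a contradiction.
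\end{proof}

\begin{lemma}\label{lem:nonprimary}
Let $A$ be an algebra that is not primary, with a homomorphism onto the algebra $\F_q$ of Theorem~\ref{th:abelian}. Then there are a term $t(x,\bar z)$ that equals $x$ identically on $\F_q$, and constants $\bar c$, such that $t(\cdot,\bar c)$ is not a permutation of $A$.
\end{lemma}

\begin{proof}
Suppose not. Every term $t(x,\bar z)$ acts linearly on $\F_q$; let $\lambda$ be the coefficient of $x$. If $\lambda\ne0$, the $q(q-1)$-st iterate of $t$ in $x$ equals $x$ on $\F_q$. So all maps $t(\cdot,\bar c)$ are permutations of $A$. This applies to $u$, and hence $A$ has the Mal'tsev term $\mu$, which acts on $\F_q$ as $x-y+z$. If $\lambda=0$, let $e$ be an idempotent power of $t(\cdot,\bar c)$ and let $o\in A$. The map $x\mapsto\mu(x,e(x),o)$ has coefficient $1$, so it is a permutation. It is constant on $e(A)$, so $e$ is constant. Thus $A$ is primary, a contradiction.
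\end{proof}

The next proposition is the only place where a derivation relies on the characteristic being positive.

\begin{proposition}\label{prop:ns}
Let $p>0$. For all $N,r,d$ there is $K$ with the following property. Suppose that each domain of $I$ is a set $\F_p^{h_v}$ of size at most $N$ with a triangular Mal'tsev operation. Suppose also that each constraint has at most $r$ variables and is closed under these operations. Then every $f\in\Fun_d$ that vanishes on $\Sol(I)$ lies in $\NS_K(I)$.
\end{proposition}

\begin{proof}
If some constraint is empty, then $1\in\NS_r(I)$ and we are done. Otherwise pad the domains with zero coordinates to a common length $h\le\log_2N$. For $x\in A_S$, let $x_i\in\F_p^S$ denote the vector of $i$-th coordinates. For a constraint $(S,C)$, let $C^i$ be the set of tuples that agree with some tuple of $C$ in coordinates $1,\dots,i$. These sets are closed under $\mu$. They define instances $I^0,\dots,I^h=I$. We prove the statement for $I^i$ and all $d$ by induction on $i$. For $i=0$, the function $f$ is zero.

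Let $i\ge1$. For $x\in C^{i-1}$ put $C_x=\{c_i: c\in C,\ c_{<i}=x_{<i}\}$. If $a,b,c\in C$ and $a_{<i}=b_{<i}$, then $\mu(a,b,c)$ agrees with $c$ below $i$ and has $i$-th coordinate $c_i+a_i-b_i$. Hence all the sets $C_x$ are cosets of one subspace $D_C$ of $\F_p^S$. Define
\[
\beta_C(x)=x_i-C_x\in\F_p^S/D_C .
\]
The zero set of $\beta_C$ is $C^i$. Moreover $\beta_C(\mu(x,y,z))=\beta_C(x)-\beta_C(y)+\beta_C(z)$: apply $\mu$ also to tuples of $C$ that agree with $x,y,z$ below $i$, and note that the terms $\eta_i$ cancel.

Extend each $\beta_C$ arbitrarily to $A_S$, and put $\beta=(\beta_C)_C$. For every $\F_p$-linear form $\lambda$, the function $\lambda\circ\beta$ lies in $\NS_r(I^i)$. Let $R'=\Sol(I^{i-1})$. Then $\Sol(I^i)=R'\cap\beta^{-1}(0)$, and $\beta(R')$ is empty or an affine subspace. It suffices to find a function $f'\in\Fun_{d+rN^d}$ that vanishes on $R'$ and satisfies $f'-f\in\NS_{d+rN^d}(I^i)$, since the induction hypothesis applies to $f'$.

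If $0\notin\beta(R')$, choose $\lambda$ with $\lambda\circ\beta=1$ on $R'$, and take $f'=f\cdot(1-\lambda\circ\beta)$.

Otherwise choose $o\in\Sol(I^i)$, and $a^1,\dots,a^s\in R'$ whose images under $\beta$ form a basis of $\beta(R')$. Let $\lambda_1,\dots,\lambda_s$ be linear forms dual to this basis. Put $c_j=-\lambda_j\circ\beta$ and $g_j(x)=\mu(x,o,a^j)$. The map $g_j$ preserves $R'$, and on $R'$ it adds $\beta(a^j)$ to $\beta$. Reading $c_j(x)$ as an integer in $\{0,\dots,p-1\}$, we see that
\[
\pi(x)=g_1^{c_1(x)}\circ\dots\circ g_s^{c_s(x)}(x)
\]
maps $R'$ into $\Sol(I^i)$. So $f'=f\circ\pi$ vanishes on $R'$. With the operators $\Delta_jf=f\circ g_j-f$, we have
\begin{equation}\label{eq:expansion}
f'=\sum_{0\le k_1,\dots,k_s<p}\binom{c_1}{k_1}\cdots\binom{c_s}{k_s}\,\Delta_s^{k_s}\cdots\Delta_1^{k_1}f .
\end{equation}
Let $|T|\le d$. The maps $g_j$ act on $A_T$ through a $p$-group. In characteristic $p$ such a group acts on the functions on $A_T$, a space of dimension at most $N^d$, by simultaneously unitriangular matrices. Hence every product of $N^d$ operators $\Delta_j$ annihilates $\Fun_d$, and only terms with $\sum_jk_j<N^d$ survive in \eqref{eq:expansion}. For $0<k<p$, the expression $\binom{c}{k}$ is a polynomial of degree $k$ in $c$ that is divisible by $c$. The term with all $k_j=0$ is $f$. Every other term is the product of some $c_j\in\NS_r(I^i)$ with a function in $\Fun_{d+r(N^d-1)}$, as required.
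\end{proof}

\begin{corollary}\label{cor:groups}
Let $G$ be a finite $p$-group. There is $K=K(G,r)$ such that $1\in\NS_K(I)$ for every unsatisfiable instance $I$ whose constraints are cosets of subgroups of $G^j$ with $j\le r$.
\end{corollary}

\begin{proof}
Cosets are closed under $xy^{-1}z$. This operation is triangular in coordinates taken along a central series with factors of order $p$.
\end{proof}

\section{Refutations}\label{sec:refutations}

For a set $X$, let $\F[X]$ be the vector space with basis $(\delta_x)_{x\in X}$. Maps between sets extend linearly to these spaces.

\begin{definition}
A \emph{$k$-system} for $I$ is a family of nonempty sets $H_S\subseteq A_S$, for $|S|\le k$, such that:
\begin{itemize}
\item[(H1)] every tuple of $H_S$ satisfies the constraints whose variables lie in $S$;
\item[(H2)] $H_T$ is the projection of $H_S$ whenever $T\subseteq S$;
\item[(H3)] for every $s\in H_S$ there is a family $\nu_T\in\F[H_T]$, for $|T|\le k$, that is compatible with projections and has $\nu_S=\delta_s$.
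\end{itemize}
\end{definition}

\begin{lemma}\label{lem:pcsystem}
If $1\notin\PC_{2k}(I)$, then the sets $H_S=\{s\in A_S:\one_s\notin\PC_{2k}(I)\}$ form a $k$-system.
\end{lemma}

\begin{proof}
Condition (H1) is clear. The indicator of a tuple is a multiple of the indicators of its restrictions, and is the sum of the indicators of its extensions to a given set. This gives (H2), and nonemptiness follows. For (H3), take a linear functional $L$ that vanishes on $\PC_{2k}(I)$ and has $L(\one_s)=1$. Put $\nu_T=\sum_{t\in A_T}L(\one_s\one_t)\,\delta_t$. If $t\notin H_T$, then $\one_s\one_t\in\PC_{2k}(I)$, so $\nu_T\in\F[H_T]$.
\end{proof}

The following constructions combine any number of systems at no cost in $k$. Only conditioning lowers the level.

\begin{lemma}\label{lem:operations}
\begin{enumerate}
\item[(a)] \emph{(Conditioning.)} Let $H$ be a $(k+j)$-system, $|T|\le j$ and $t\in H_T$. The sets $G_S=\{s|_S: s\in H_{S\cup T},\ s|_T=t\}$ form a $k$-system with $G_S\subseteq H_S$, and $G_v=\{t_v\}$ for $v\in T$.
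\item[(b)] \emph{(Images.)} Let $H^1,\dots,H^j$ be $k$-systems. Let $Y$ be a set of new variables, and give each $y\in Y$ a variable $v(y)\in V$ and a map $g_y$ defined on $A_{v(y)}^j$. For $T\subseteq Y$ with $|T|\le k$, let $G_T$ consist of the tuples
\[
\bigl(g_y(h^1_{v(y)},\dots,h^j_{v(y)})\bigr)_{y\in T},\qquad h^i\in H^i_{v(T)}.
\]
Then $G$ satisfies \emph{(H2)} and \emph{(H3)}.
\item[(c)] Unions of $k$-systems are $k$-systems. For an $(N,r)$-instance, so is the result of applying a term coordinatewise to $k$-systems.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b), condition (H2) is immediate, and so is (H1) in (a). For (H3) in (a), take $\nu$ with $\nu_{S\cup T}=\delta_s$. For each $U$, keep the part of $\nu_{U\cup T}$ on which $x_T=t$, and project it to $U$. For (H3) in (b), take $\nu^i$ with $\nu^i_{v(T)}=\delta_{h^i}$. For each $U\subseteq Y$, take the image of $\nu^1_{v(U)}\otimes\dots\otimes\nu^j_{v(U)}$ under the maps $g_y$. The claim about unions is clear, and the claim about terms follows from (b) because constraints are subuniverses.
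\end{proof}

In particular, if an $(N,r)$-instance has a $k$-system, then it has a largest one, and this consists of subuniverses. We need one more algebraic fact, which is known in essence \cite{BKS15}.

\begin{lemma}\label{lem:simple}
Let $B$ be a simple, absorption-free algebra that is not abelian.
\begin{enumerate}
\item[(a)] A subdirect subuniverse of $B^2$ is either $B^2$ or the graph of a bijection.
\item[(b)] If $n\ge2$ and all binary projections of a subuniverse $Q$ of $B^n$ equal $B^2$, then $Q=B^n$.
\item[(c)] There is a tuple $(b_1,\dots,b_j)$ such that, for every $b\in B$, some term $t_b$ takes the value $b$ on all tuples that differ from $(b_1,\dots,b_j)$ in at most one position.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be a subdirect subuniverse of $B^{n-1}\times B$. The connected components of this bipartite graph induce a congruence of the last factor. By simplicity and Theorem~\ref{th:absorption}, either $Q=B^n$ or the last coordinate is a function of the others. This proves (a).

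For (b), let $n\ge3$ and assume by induction that all projections to $n-1$ coordinates are full. If $Q\ne B^n$, then every coordinate is a function of the others. Fixing $n-3$ coordinates gives a homomorphism $B^2\to B$ whose table is a Latin square. A class of its kernel is the graph of an automorphism. Applying the inverse automorphism to one coordinate, we see that the diagonal is a congruence class of $B^2$. So $B$ is abelian, a contradiction.

For (c), list every element of $B$ three times, and let $P$ be the set of tuples that differ from this list in at most one position. The restrictions of the $j$-ary terms to $P$ form a subuniverse of $B^P$. Each of its binary projections contains the diagonal and a pair outside it. By (a) and (b), the subuniverse is all of $B^P$.
\end{proof}

\begin{theorem}\label{th:systems}
Suppose that every prime $q\le N$ other than $p$ divides $m$. For every $r$ there is $k$ such that each $(N,r)$-instance with a $k$-system has a solution.
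\end{theorem}

\begin{proof}
We may assume $r\ge N$. List the algebras with at most $N$ elements that are not primary, up to isomorphism and in order of nondecreasing size. The \emph{rank} of an instance is the largest position in this list of one of its domains, or $0$ if all domains are primary. By induction on $\rho$, we find $k_\rho\ge r$ that works for all instances of rank at most $\rho$.

\emph{Rank $0$.} If all domains are singletons, (H1) suffices. Otherwise Lemma~\ref{lem:triangular} and the hypothesis on $m$ show that $p>0$ and that every domain is some $\F_p^h$ on which the term \eqref{eq:maltsev} is triangular. If there is no solution, then $1\in\NS_k(I)$ for the constant $k$ of Proposition~\ref{prop:ns}. But a family $\nu$ as in (H3) defines a linear functional on $\Fun_k$ that agrees with $\nu_S$ on the functions of $x_S$: define it on the product basis and use compatibility. This functional sends $1$ to $1$ and vanishes on the local axioms, a contradiction.

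\emph{Rank $\rho\ge1$.} Let $A$ be the $\rho$-th algebra in the list. The cases below specify a number $j\ge2$ that depends only on $A$. Put $k=\max(k_{\rho-1},j)$ and $k_\rho=k+j$. Let $H$ be the largest $k_\rho$-system of $I$. Replace each domain $A_v$ by the subalgebra $H_v$, which does not increase the rank. Let $X$ be the set of variables whose domain is now a copy of $A$.

Call a $k$-system $G$ with $G_S\subseteq H_S$ a \emph{subsystem}. Subsystems are closed under unions and terms. In the first two cases we find a subsystem $G$ such that all $G_v$ are subuniverses and $G_v\ne A$ for $v\in X$. Restricting the domains to the sets $G_v$ then lowers the rank, and induction gives a solution.

\smallskip
\emph{Case 1: a proper subuniverse $C$ absorbs $A$}, by a term $t$ of arity $j$. Call $Y\subseteq X$ \emph{good} if some subsystem has $G_v\subseteq C$ for all $v\in Y$. We claim that $Y$ is good if and only if $H_S$ meets $C^S$ for all $S\subseteq Y$ with $|S|\le j$.

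Necessity is clear, since $k\ge j$. For sufficiency use induction on $|Y|$. If $|Y|\le j$, apply conditioning. Otherwise choose distinct $v_1,\dots,v_j\in Y$ and subsystems $G^i$ for the sets $Y\setminus\{v_i\}$. At each $v\in Y$, all but at most one of the sets $G^i_v$ lie in $C$. So $t(G^1,\dots,G^j)$ shows that $Y$ is good.

Take a maximal good set $Y$ and the largest subsystem $G$ that witnesses it. Then $G$ consists of subuniverses. Suppose that $G_v$ meets $C$ for some $v\in X\setminus Y$. By (H2), the set $G_{S\cup\{v\}}$ meets $C^{S\cup\{v\}}$ for all $S\subseteq Y$ with $|S|<j$. By the claim $Y\cup\{v\}$ is good, a contradiction. Hence $G_v\ne A$ for all $v\in X$.

\smallskip
In the remaining cases $A$ is absorption-free. Fix a homomorphism $\chi$ of $A$ onto a simple algebra $B$ with $|B|>1$.

\smallskip
\emph{Case 2: $B$ is not abelian.} Take $j$ and the terms $t_b$ from Lemma~\ref{lem:simple}(c). Let $X_0\subseteq X$ be maximal such that $\chi(H_{\{v,v'\}})=B^2$ for all distinct $v,v'\in X_0$. We claim that for all $b\in B$ and $Y\subseteq X_0$ there is a subsystem with $\chi(G_v)=\{b\}$ for $v\in Y$.

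If $|Y|\le j$, then $\chi(H_Y)=B^Y$ by Lemma~\ref{lem:simple}(b), and we apply conditioning. Otherwise choose distinct $v_1,\dots,v_j\in Y$. By induction there are subsystems $G^i$ for the element $b_i$ and the set $Y\setminus\{v_i\}$. Then $t_b(G^1,\dots,G^j)$ is as required.

Now fix $b$ and take the largest subsystem $G$ for $b$ and $X_0$. It consists of subuniverses. Let $v\in X\setminus X_0$. By maximality and Lemma~\ref{lem:simple}(a), there is $v'\in X_0$ for which $\chi(H_{\{v,v'\}})$ is the graph of a bijection. Hence $\chi(G_v)$ is a singleton for every $v\in X$.

\smallskip
\emph{Case 3: $B$ is abelian.} Put $j=2$. By Theorem~\ref{th:abelian} and Lemma~\ref{lem:nonprimary}, there are a term $t(x,z_1,\dots,z_s)$ that equals $x$ on $B$, and constants $\bar c$, such that $t(\cdot,\bar c)$ is not a permutation of $A$.

We define an instance $J$ whose solutions are families of maps $\varphi_v\colon A_v\to A_v$. Its variables are the pairs $(v,a)$ with $a\in A_v$, standing for the values $\varphi_v(a)$. The domain of $(v,a)$ is $\chi^{-1}(\chi(a))$ if $v\in X$, and $A_v$ otherwise. The constraints say that:
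\begin{itemize}
\item $(\varphi_v(c_v))_{v\in S}\in C$, for each constraint $(S,C)$ of $I$ and each $c\in C$;
\item $\varphi_v$ is a term map of $A_v$, for each $v$.
\end{itemize}
The term maps form a subuniverse of $A_v^{A_v}$. So $J$ is an $(N,r)$-instance, and its rank is less than $\rho$.

Fix $v_0\in X$. Conditioning gives subsystems $G^1,\dots,G^s$ with $G^i_{v_0}=\{c_i\}$. Apply Lemma~\ref{lem:operations}(b) to them, with the maps $g_{(v,a)}(\bar z)=t(a,\bar z)$. The values lie in the domains of $J$ because $t$ equals $x$ on $B$. Condition (H1) holds because the constraints of $I$ are closed under $t$. We obtain a $k$-system for $J$, together with the further unary constraints $\varphi_{v_0}(a)=t(a,\bar c)$ for $a\in A$. By induction, $J$ has a solution in which $\varphi_{v_0}$ is not a permutation.

Compose these solutions over all $v_0\in X$, and let $e$ be an idempotent power of the result. Then $e$ preserves all constraints of $I$, each $e_v$ is a term map, and $e_v$ is not surjective for $v\in X$. A primary domain is left unchanged or becomes a singleton. Every other domain is left unchanged or becomes smaller. So the retract $e(I)$ has rank less than $\rho$. It has the $k$-system $e(H)$, by Lemma~\ref{lem:operations}(b). By induction it has a solution, which is also a solution of $I$.
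\end{proof}

\section{Locality of Ideal Membership}\label{sec:locality}

The reductions of the previous section discard solutions, so they do not show that a polynomial vanishing on all solutions is derivable. This section supplies the missing step. Here $m$ and $\F$ are arbitrary.

Call a function on $A_V$ \emph{$K$-local for $R\subseteq A_V$} if it is a sum of functions that each depend on at most $K$ variables and vanish on $R$. Two properties are immediate.
\begin{itemize}
\item[(P1)] The product of a $K$-local function and a member of $\Fun_j$ is $(K+j)$-local.
\item[(P2)] If $f$ is $K$-local for $R'$, and a coordinatewise map $\psi$ sends $R$ into $R'$, then $f\circ\psi$ is $K$-local for $R$.
\end{itemize}

\begin{theorem}\label{th:local}
For all $N,r,d$ there is $K$ such that, for every $(N,r)$-instance $I$, every $f\in\Fun_d$ that vanishes on $R=\Sol(I)$ is $K$-local for $R$.
\end{theorem}

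\begin{proof}
We may assume $R\neq\emptyset$. Let $M$ be the monoid of term maps of the algebra $R$, and $\F[M]$ its monoid algebra. The monoid acts on each projection $R_T$, and the action of $t(\cdot,\bar c)$ on $R_T$ depends only on $t$ and on the restrictions of the constants to $T$. The functions on $R_T$ form a right $\F[M]$-module under $g\cdot\varphi=g\circ\varphi$.

A \emph{dependency} is a family $\ff=(f_T)_{|T|\le d}$ of functions $f_T\colon R_T\to\F$ whose sum vanishes on $R$. For $K\ge d$, call it \emph{$K$-local} if, after each $f_T$ is extended to $A_T$, the sum $f=\sum_Tf_T$ is $K$-local. This does not depend on the extensions. By (P2) it is also unaffected if we replace each $A_v$ by $R_v$, and we assume $A_v=R_v$ whenever convenient. The dependencies form an $\F[M]$-module, and by (P2) the $K$-local ones form a submodule.

Say that $\ff$ has \emph{type $(b,h)$} if, for every $T$ with $f_T\ne0$,
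\[
|R_T|\le b\qquad\text{and}\qquad\dim f_T\,\F[M]\le h .
\]
Every dependency has type $(N^d,N^d)$. We find, by lexicographic induction on $(b,h)$ with $h\le b$, a number $K(b,h)\ge d$ such that all dependencies of type $(b,h)$, in all $(N,r)$-instances, are $K(b,h)$-local. For $h=0$ take $K(b,0)=d$. For $h\ge1$ put
\[
K=K(b,h)=\max\{K(b-1,b-1)+d,\ \ K(b,h-1)+(m-1)d,\ \ K_0\},
\]
where $K_0$ is the constant of Proposition~\ref{prop:ns} if $p>0$, and $K_0=0$ otherwise. With this $K$ fixed, we use a further induction on $|R|$. If $R=\{o\}$, then $f=\sum_T(f_T-f_T(o))$ is $d$-local. So let $|R|>1$.

\smallskip
\emph{Reduction to one simple module.} Write $1\in\F[M]$ as a sum of primitive idempotents $\varepsilon$. Each $\ff\varepsilon$ is a dependency of type $(b,h)$, so we may assume $\ff=\ff\varepsilon\ne0$. The indecomposable projective module $\varepsilon\F[M]$ has a unique maximal submodule, with simple quotient $\Sigma$. The same is then true of its nonzero quotients, with the same $\Sigma$. These include $\ff\,\F[M]$ and each nonzero module $U_T=f_T\,\F[M]$. Let $U_T'$ be the maximal submodule of $U_T$, and put $U'_T=0$ if $f_T=0$.

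Suppose that some idempotent $e\in M$ other than the identity has $\Sigma e\ne0$. Then there is $a\in\F[M]$ such that $\ff'=\ff ae$ lies outside the maximal submodule of $\ff\,\F[M]$, and hence generates this module. The family $e$ preserves the constraints, and $\Sol(e(I))=e(R)$. Term maps of $e(R)$ are restrictions of term maps of $R$. So $\ff'$ restricts to a dependency of type $(b,h)$ for $e(I)$. Since $|e(R)|<|R|$, the restriction is $K$-local. By (P2), $\ff'=\ff'e$ is $K$-local, and therefore so is $\ff$.

We may thus assume that every idempotent other than the identity annihilates $\Sigma$. Let $J\subseteq M$ be the ideal of non-permutations. Long products of its members have an idempotent factor from $J$, so they annihilate $\Sigma$. The submodule $\Sigma\,\F[J]$ therefore cannot equal $\Sigma$, and it is zero. In summary:
\begin{equation}\label{eq:apex}
\text{permutations in $M$ act invertibly on $\Sigma$, and all other members act as zero.}
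\end{equation}

\smallskip
\emph{Case 1: some twins act differently on $\Sigma$.} Fix $T_0$ with $f_{T_0}\ne0$. For $s\in R_{T_0}$, let $R^s$ be the set of solutions that extend $s$. We claim that $(R^s)_T\ne R_T$ whenever $f_T\ne0$.

Suppose that $(R^s)_T=R_T$. The module $\Sigma$ is a subquotient of the functions on $R_T$. So the constants of any term map can be replaced by members of $R^s$ with the same restrictions to $T$, without changing its action on $\Sigma$. But $\Sigma$ is also a subquotient of the functions on $R_{T_0}$, so all choices of constants in $R^s$ give the same action. Then all twins act alike, a contradiction.

Hence $\ff$ restricts to a dependency of type $(b-1,b-1)$ for the instance $I$ with the added unary constraints $x_{T_0}=s$. So $f$ is $K(b-1,b-1)$-local for $R^s$, and $f\one_s$ is $K$-local for $R$. For $s\in A_{T_0}\setminus R_{T_0}$, the function $f\one_s$ is $2d$-local. Summing over all $s$ shows that $f$ is $K$-local.

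\smallskip
From now on twins act alike on $\Sigma$. By \eqref{eq:apex}, every twin of a permutation is a permutation.

\smallskip
\emph{Case 2: $R$ has a splitting.} By a \emph{splitting} we mean an operation $g(x_1,\dots,x_j)$, with $2\le j\le m$, that is obtained from a term by fixing some arguments to constants and has two properties: $g(x,\dots,x)=x$, and fixing all but one of its arguments never gives a permutation.

Regard $f_T\circ g$ as a tensor in the $j$-th tensor power of the space of functions on $R_T$. Each slice of it, in any direction, has the form $f_T\cdot\varphi$ with $\varphi\in J$. By \eqref{eq:apex} all slices lie in $U_T'$, so $f_T\circ g\in(U'_T)^{\otimes j}$. Put $U'=\bigoplus_TU'_T$, and let $U_0\subseteq U'$ be the subspace of dependencies. Its members have type $(b,h-1)$, so they are $K(b,h-1)$-local.

The tensor $\Phi=\sum_Tf_T\circ g\in(U')^{\otimes j}$ defines the zero function on $R^j$. The kernel of a tensor power of a linear map is the sum of the subspaces obtained by putting the kernel of the map in one factor. Thus
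\[
\Phi\in\sum_{i=1}^jU'\otimes\dots\otimes U'\otimes\underset{i}{U_0}\otimes U'\otimes\dots\otimes U' .
\]
Extend all functions on $R_T$ by zero to $A_T$, and multiply the $j$ tensor factors as functions on $A_V$. Since $g(x,\dots,x)=x$, this sends $\Phi$ to $f$. By (P1), $f$ is $(K(b,h-1)+(j-1)d)$-local.

\smallskip
\emph{Case 3: $R$ has no splitting.} We show that $R$ is primary. Since $w$ is not a splitting, fixing all but one of its arguments in some way gives a permutation. Each map $u(\cdot,y)$ is a twin of it, by the WNU identities, and so is a permutation. Hence $R$ has a Mal'tsev term $\mu$.

Fix $o\in R$. For each $y$, the map $\mu(\cdot,y,o)$ is a twin of the identity. So it is a permutation, and a suitable iterate $\mu'(\cdot,y)$ inverts it for all $y$. Suppose that $e\in M$ is idempotent but is neither the identity nor a constant. Then $\psi(x)=\mu(x,e(x),o)$ is constant on $e(R)$, so it is not a permutation. The operation $g(x_1,x_2)=\mu'(\psi(x_1),e(x_2))$ is then a splitting, a contradiction. Thus every member of $J$ is nilpotent, and $R$ is primary.

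By Lemma~\ref{lem:triangular}, the maps $\mu(\cdot,o,a)$ with $a\in R$ generate a $q$-group $G$, for some prime $q$. This group is transitive on $R$, since $\mu(o,o,a)=a$. It acts trivially on $\Sigma$, since its generators are twins of the identity.

Suppose that $q\ne p$, and let $f_T\ne0$. By Maschke's theorem and transitivity, the functions on $R_T$ modulo the constants have no trivial $G$-composition factor. So $\Sigma$ is the module of constant functions. Constant maps act on this module as the identity, which contradicts \eqref{eq:apex}.

Hence $q=p$. Each $A_v=R_v$ is primary, and has order a power of $p$ because $G$ acts on it transitively. By Lemma~\ref{lem:triangular} and Proposition~\ref{prop:ns}, $f\in\NS_{K_0}(I)$. Local axioms vanish on $R$, so $f$ is $K_0$-local.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:locality}]
Equip $\Lambda$ with the WNU and apply Theorem~\ref{th:local}, with $K\ge d$. The normal forms of the resulting local functions lie in the ideal, and they sum to the normal form of the given polynomial. The difference between a monomial of degree at most $d$ and its normal form also lies in the ideal, and involves at most $d$ variables.
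\end{proof}

\section{The Dichotomy}\label{sec:dichotomy}

For the lower bounds we use two published results. The first refines a theorem of Mar\'oti and McKenzie \cite{MM08}. Its algebras may have any set of operations.

\begin{theorem}[{\cite[Lemma 4.5]{Zhu21}}]\label{th:zhuk}
Let $\mathbf A$ be a finite idempotent algebra without a WNU term of arity $m\ge3$. Then some quotient of a subalgebra of $\mathbf A$, with at least two elements, satisfies one of the following. Either all its operations are projections, or it can be identified with $\Z_q^s$, for a prime $q\mid m$, so that the relation $x_1+x_2=x_3+x_4$ is invariant.
\end{theorem}

\begin{theorem}[\cite{BGIP01}]\label{th:tseitin}
Let $q\ne p$ be a prime. The Tseitin systems modulo $q$ on bounded-degree expanders form an infinite family of unsatisfiable systems $E$ of $O(n)$ linear equations in $n$ variables over $\Z_q$ that require $\PC$ degree $\Omega(n)$ over $\F$.
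\end{theorem}

Each equation of these systems has coefficients $\pm1$ and involves at least three, and boundedly many, variables. By Lemma~\ref{lem:encoding}, the bound does not depend on the encoding.

\begin{proposition}\label{prop:lower}
Suppose that $\Gamma$ has no idempotent WNU polymorphism of some arity $m\ge3$ not divisible by $p$. Then there is an infinite family of instances $I$ of $\CSP(\Gamma)$, with $n$ variables and $O(n)$ constraints, and with distinguished variables $(z_a)_{a\in\Lambda}$, such that:
\begin{enumerate}
\item[(a)] every solution $x$ makes $a\mapsto x_{z_a}$ a unary polymorphism of $\Gamma$;
\item[(b)] the indicator $f$ of ``$z_a=a$ for all $a$'' vanishes on all solutions;
\item[(c)] $f\in\PC_k(I)$ only if $k=\Omega(n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem~\ref{th:zhuk} to $\Lambda$ with all idempotent polymorphisms of $\Gamma$. We obtain a prime $q\ne p$, a set $B_0\subseteq\Lambda$ with $|B_0|\ge2$, and a surjection $\pi\colon B_0^j\to\Z_q^s$ with the following property: the preimage of the solution set of any linear equation is invariant under all idempotent polymorphisms. In the second case of the theorem take $j=1$. Linear equations are invariant there because they can be defined from $x_1+x_2=x_3+x_4$ and singletons. In the first case take any prime $q\ne p$, take $j$ large, and let $\pi$ be any surjection onto $\Z_q$ that factors through the $j$-th power of the quotient.

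Let $E$ be as in Theorem~\ref{th:tseitin}. Regard it as a system over $\Z_q^s$ by embedding $\Z_q$ as the first coordinate. It remains unsatisfiable. Represent each variable of $E$ by a block of $j$ variables over $\Lambda$.

For each equation, write the tuples of its preimage $Q$ as the columns of a matrix, with $c$ columns say. The rows are distinct and nonconstant, because the equation has at least three variables. Introduce a fresh copy of $\Lambda^c$ as a set of variables, with the constraints which say that an assignment $\Lambda^c\to\Lambda$ is a polymorphism. Identify each row with the corresponding block variable, and each tuple $(a,\dots,a)$ with $z_a$. This defines $I$, and (a) holds.

In a solution with $z_a=a$ for all $a$, each copy carries an idempotent polymorphism. The blocks of each equation then form a tuple of $Q$, and $\pi$ gives a solution of $E$. This proves (b).

For (c), substitute the constant $a$ for $z_a$. For the block of a variable of $E$, substitute a fixed $\pi$-preimage of its value. When an equation holds, its blocks form some column $i$ of its matrix, and we substitute for each remaining variable $\bar a$ of its copy the entry $\bar a_i$. When it fails we substitute arbitrarily. Projections are polymorphisms, so Lemma~\ref{lem:subst} applies. The substitution sends $f$ to $1$. Hence $f\in\PC_k(I)$ implies $1\in\PC_{O(k)}(E)$, and $k=\Omega(n)$.
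\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:membership}]
The lower bound is Proposition~\ref{prop:lower} together with Lemma~\ref{lem:encoding}, since $f$ is given by a polynomial of fixed degree.

For the upper bound, choose $m\ge3$ that is not divisible by $p$ and is divisible by every other prime up to $N=|\Lambda|$. With an idempotent WNU of arity $m$, the instances of $\CSP(\Gamma)$ are $(N,r)$-instances for some $r$. Let $K$ be given by Theorem~\ref{th:local} and $k$ by Theorem~\ref{th:systems}.

A function $f\in\Fun_d$ that vanishes on $R=\Sol(I)$ is a linear combination of indicators $\one_s$ with $s\in A_S\setminus R_S$ and $|S|\le K$. Each of them lies in $\PC_{2(k+K)}(I)$. Otherwise $1\notin\PC_{2(k+K)}(I)$, and Lemma~\ref{lem:pcsystem} gives a $(k+K)$-system with $s\in H_S$. Conditioning then gives a $k$-system for $I$ with the added unary constraints $x_S=s$. By Theorem~\ref{th:systems}, some solution extends $s$, a contradiction. Thus $f\in\PC_{2(k+K)}(I)$, and Lemma~\ref{lem:encoding} completes the proof.
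\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:refutation}]
Let $e$ be an idempotent unary polymorphism with smallest image. The restriction $\Gamma'$ of $\Gamma$ to $e(\Lambda)$ is a core. An instance is satisfiable over $\Gamma$ if and only if it is satisfiable over $\Gamma'$. Lemma~\ref{lem:subst}, applied to $e$ and to the inclusion, shows that the two refutation degrees agree up to a constant factor.

Next, $\Gamma$ has a WNU of arity $m$ if and only if $\Gamma'$ has an idempotent one. In one direction, restrict the WNU to $e(\Lambda)$, apply $e$, and then apply the inverse of the resulting diagonal map, which is an automorphism of the core. In the other direction, apply $e$ to the arguments.

The upper bound is now the case $d=0$ of Theorem~\ref{th:membership} for $\Gamma'$. For the lower bound, take the instances of Proposition~\ref{prop:lower} for $\Gamma'$. By (a), any solution is an automorphism on the variables $z_a$. Composing with its inverse gives a solution on which $f=1$, contrary to (b). So the instances are unsatisfiable. Finally, $1\in\PC_k(I)$ implies $f\in\PC_{k+|\Lambda|}(I)$, so $k=\Omega(n)$ by (c).
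\end{proof}

The upper bounds use a WNU of a single arity that depends only on $|\Lambda|$ and $p$. The side of each dichotomy on which a given language lies is therefore decidable.

\section{Future work}

For Nullstellensatz, which is the system $\NS_k$ above, the classification must be different. The induction principle is expressible with the order relation on $\{0,1\}$ and constants, and it requires logarithmic Nullstellensatz degree \cite{BP98}. Is interpreting this order the only further obstruction to constant degree? Proposition~\ref{prop:ns} settles the case of triangular Mal'tsev operations. Theorem~\ref{th:local} reduces the membership version of the question to refutations of instances with constants.

The quantitative picture also remains open. Our bound for refutations is obtained by induction over all algebras of a given size, and our bound for membership grows rapidly with $d$. It would be useful to know whether degree $O(d)$ always suffices in positive characteristic.

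\end{document}
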